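\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cf}{\mathrm{cf}}
\newcommand{\bb}{\mathbb}
\newcommand{\chm}{\check{\mathrm{H}}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\res}{\!\restriction\!}
\newcommand{\Coll}{\mathrm{Coll}}
\newcommand{\Succ}{\mathrm{Succ}}
\newcommand{\Hull}{\mathrm{Hull}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\GCH}{\mathsf{GCH}}

\begin{document}

\title[The cohomology of the ordinals on and off the diagonal]{The Cohomology of the Ordinals\\ on and off the Diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

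\thanks{{\it 2020 MSC}: 03E05, 03E35, 03E55, 55N05.\newline
{\it Key words and phrases.} ordinal, \v{C}ech cohomology, $n$-coherence, uniformization, L\'evy collapse, supercompact cardinal.}

\begin{abstract}
We show that it is consistent, relative to infinitely many supercompact cardinals, that for every $n\geq 1$ the $n^{\mathrm{th}}$ \v{C}ech cohomology group of an ordinal, with any nontrivial constant coefficients, is nonzero exactly when the ordinal has cofinality $\omega_n$. This answers the main question of Bergfalk and Lambie-Hanson in its global form.

We then settle the question of whether $\chm^n(\omega_n,\bb{Z})\neq 0$ is a theorem of $\ZFC$. It is for $n=2$, and for every nontrivial coefficient group. It is not for any $n\geq 3$: the groups $\chm^n(\omega_n,\bb{Z})$ $(n\geq 3)$ all vanish in a model of $\GCH$ whose construction needs no large cardinals.
\end{abstract}
\maketitle

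\section{Introduction}

Todorcevic's walks produce, in $\ZFC$, nontrivial coherent families of functions on $\omega_1$. Bergfalk and Lambie-Hanson \cite{BLH} placed these families at the first level of a hierarchy: the \v{C}ech cohomology groups $\chm^n(\delta,\mathcal{A}_d)$ of an ordinal $\delta$, where $\mathcal{A}_d$ is the sheaf of locally constant functions to an abelian group $A$. For $n\geq 1$ these groups vanish when $\cf(\delta)<\omega_n$ \cite{Goblot}. On the \emph{diagonal} $\cf(\delta)=\omega_n$ they are nonzero for suitably large $A$ \cite{Mitchell72}.

The main consistency results of \cite{BLH} go in opposite directions. If $\mathrm{V}=\mathrm{L}$ then $\chm^n(\lambda,\mathcal{A}_d)\neq 0$ for all nontrivial $A$ and all regular $\lambda\geq\omega_n$ that are not weakly compact \cite[Corollary 3.27]{BLH}. On the other hand, it is consistent relative to large cardinals that $\chm^1$ is nonzero only in cofinality $\omega_1$ \cite[Theorems 3.12 and 3.16]{BLH}. Two problems remained. The first is whether the latter result extends to higher degrees \cite[Question 4.1]{BLH}. The second is whether, on the diagonal, the former result needs any hypothesis at all, and in particular whether $\chm^n(\omega_n,\bb{Z}_d)\neq 0$ is provable in $\ZFC$ \cite[\S 3.2]{walks}. We solve both.

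\begin{maintheorem}\label{A}
If there are infinitely many supercompact cardinals, then in some forcing extension, for every $n\geq 1$, every nontrivial abelian group $A$, and every ordinal $\delta$,
\[\chm^n(\delta,\mathcal{A}_d)\neq 0\quad\text{if and only if}\quad\cf(\delta)=\omega_n.\]
\end{maintheorem}

\begin{maintheorem}[$\ZFC$]\label{B}
$\chm^2(\omega_2,\mathcal{A}_d)\neq 0$ for every nontrivial abelian group $A$.
\end{maintheorem}

\begin{maintheorem}\label{C}
Assume $\GCH$. In some forcing extension preserving all cofinalities and $\GCH$, for every $n\geq 3$ and every abelian group $A$,
\[\chm^n(\omega_n,\mathcal{A}_d)=0\quad\text{if and only if}\quad|A|<\aleph_n.\]
\end{maintheorem}

The bound on $|A|$ in Theorem \ref{C} cannot be improved in any model (Lemma \ref{large}). Its cardinal arithmetic is also largely unavoidable: if $\chm^n(\omega_n,\bb{Z}_d)=0$ then $2^{\aleph_{n-2}}=\aleph_{n-1}$ (Theorem \ref{arithmetic}).

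The closest earlier work that we know of is the following. Starting from a huge cardinal, Eskew and Hayut \cite{EH} obtained the partition hypotheses $\mathrm{PH}_n(\omega_m)$ of \cite{BBMT} for all $n<m<\omega$, and Li \cite{Li} showed that $\mathrm{PH}_n(\kappa)$ implies $\chm^n(\kappa,\mathcal{A}_d)=0$ for all $A$. Together these give the vanishing in Theorem \ref{A} for cofinalities below $\aleph_\omega$. Theorem \ref{A} covers all cofinalities, from a hypothesis of lower consistency strength. On the diagonal, nonvanishing results for small coefficient groups in degrees $n\geq 2$ have relied on guessing principles: diamonds in \cite{BLH} and, for closely related inverse systems, weak diamonds in \cite{VV,CLH} and $\clubsuit$-principles in \cite{Casarosa}. An expanded version of \cite{BLH}, joint with Zhang, is announced in \cite{walks}; we have not seen it.

The paper is arranged as follows:
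\begin{itemize}
\item In Sections \ref{cochains} and \ref{coefficients} we set up a calculus of cochains and treat large coefficient groups.
\item In Section \ref{uniformization} we show that vanishing on the diagonal implies a uniformization principle.
\item In Section \ref{second} we refute that principle at $\omega_2$, proving Theorem \ref{B}. The refutation adapts Shelah's argument against club uniformization \cite[Appendix, Theorem 3.6]{PIF}; see also \cite{Roslanowski}.
\item In Section \ref{descent} we prove a descent theorem, which says when a cocycle trivialized by forcing was already trivial. In Section \ref{off} we deduce Theorem \ref{A}.
\item In Sections \ref{forcing} and \ref{on} we prove Theorem \ref{C}. The iteration is patterned on Shelah's model of $\GCH$ with uniformization at $\omega_2$ \cite{SK}, and it uses the diamond-guided fusion of Ros\l anowski--Shelah \cite{RS} and Eisworth \cite{Eisworth}.
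\end{itemize}

\subsection{Notation and conventions}
Finite sets of ordinals are identified with increasing tuples $\vec\alpha$, and $\vec\alpha^i$ is $\vec\alpha$ with its $i$-indexed entry deleted. For a set $X$ of ordinals, $\cf(X)$ is the cofinality of its order type. We write $S^\lambda_\kappa=\{\delta<\lambda\mid\cf(\delta)=\kappa\}$, and $A^{(\kappa)}$ for the direct sum of $\kappa$ copies of $A$. All groups are abelian, and $\theta$ is always a sufficiently large regular cardinal. A forcing is \emph{$\kappa$-closed} (\emph{$\kappa$-directed closed}) if its decreasing sequences (directed subsets) of size less than $\kappa$ have lower bounds. We refer to \cite{Cummings} for standard facts on iterations and elementary embeddings.

\section{Cocycles and ZFC Results}

\subsection{Cochains and primitives}\label{cochains}
For a set $X$ of ordinals, a group $A$, and $k\geq 0$, let
\[C^k(X,A)=\prod_{\vec\alpha\in[X]^{k+1}}\bigoplus_{\alpha_0}A,\qquad df(\vec\alpha)=\sum_{i=0}^{k+1}(-1)^if(\vec\alpha^i)\res\alpha_0\quad(f\in C^k(X,A)).\]
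Elements of $\bigoplus_\alpha A$ are viewed as finitely supported functions $\alpha\to A$, and the \emph{values} of $f$ are the elements $f(\vec\alpha)(\xi)$ of $A$. We augment this complex by $C^{-1}(X,A)=\bigoplus_{\sup X}A$, with $df(\alpha)=f\res\alpha$, and write $\HH^k(X,A)$ for the cohomology of the augmented complex. Note that $d$ is injective on $C^{-1}$. If $c=db$ we call $b$ a \emph{primitive} of $c$. For $Y\subseteq X$, restriction $f\mapsto f\res Y$ is a chain map. It is surjective, since cochains may be extended by zero.

For ordinals $\delta$ and $n\geq 1$ we have $\HH^n(\delta,A)\cong\chm^n(\delta,\mathcal{A}_d)$, and this is also the group of $n$-coherent families modulo the $n$-trivial ones \cite[Theorems 2.29 and 2.30]{BLH}. We work with $\HH^n$ from now on.

\begin{fact}\label{facts}\hfill
\begin{enumerate}
\item If $Y$ is cofinal in $X$, then restriction induces isomorphisms $\HH^k(X,A)\cong\HH^k(Y,A)$. In particular, every cocycle on $Y$ extends to a cocycle on $X$.
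\item If $k\geq 1$ and $\cf(X)<\omega_k$, then $\HH^k(X,A)=0$.
\item If $\cf(X)>\omega$, then $\HH^0(X,A)=0$.
\item If $\HH^k(\cf(\delta),A)\neq 0$ and $k\geq 1$, then $\HH^k(\delta,A)\neq 0$.
\end{enumerate}
\end{fact}
Item (1) is the cofinality theorem for derived limits \cite{Mitchell73}. Item (2) is Goblot's theorem \cite{Goblot}, as in \cite[\S 2.5]{BLH}, and item (4) is \cite[Lemma 3.1]{BLH}. For item (3), observe that a $0$-cocycle is a function on $\sup X$ whose restriction to each $\alpha\in X$ has finite support.

For $f\in C^k(X,A)$ and $\delta\in X$, define $f_\delta\in C^{k-1}(X\cap\delta,A)$ by $f_\delta(\vec\alpha)=(-1)^kf(\vec\alpha,\delta)$. When $k=0$ this means $f_\delta=f(\delta)\res\sup(X\cap\delta)$. Writing $f\res\delta$ for $f\res(X\cap\delta)$, we have
\begin{equation}\label{homotopy}
(df)_\delta+d(f_\delta)=f\res\delta.
\end{equation}
So for $k\geq 1$, a $k$-cochain $c$ is a cocycle if and only if each $c_\delta$ is a primitive of $c\res\delta$. If $X$ has order type $\omega_k$, we may therefore build a $k$-cocycle on $X$ by recursion, choosing at each stage $\delta$ any primitive $c_\delta$ of $c\res\delta$. One exists by Fact \ref{facts}(2), and we are free to add a cocycle to it.

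\subsection{Large coefficients and diamonds}\label{coefficients}

\begin{lemma}\label{channels}
If $\kappa<\lambda$ are infinite cardinals, then $\HH^k(\lambda,A)\cong\HH^k(\lambda,A^{(\kappa)})$.
\end{lemma}
\begin{proof}
The set $X$ of ordinal products $\kappa\cdot\alpha$ $(\alpha<\lambda)$ is cofinal in $\lambda$. The identifications $\bigoplus_{\kappa\cdot\alpha}A=\bigoplus_\alpha A^{(\kappa)}$ make the complexes $C^\bullet(X,A)$ and $C^\bullet(\lambda,A^{(\kappa)})$ isomorphic.
\end{proof}

The next lemma is a variant of Mitchell's theorem \cite{Mitchell72}; compare \cite{CLH}.

\begin{lemma}\label{large}
If $k\geq 0$, $\cf(X)=\omega_k$, and $A$ contains a direct sum $B$ of $\aleph_k$ nontrivial cyclic groups, then $\HH^k(X,A)\neq 0$. In particular, this holds if $k\geq 1$ and $|A|\geq\aleph_k$.
\end{lemma}
\begin{proof}
The last sentence follows because the rank of an uncountable group equals its cardinality. We show by induction on $k$ that some $B$-valued $k$-cocycle on $X$ has no primitive over any group $A\supseteq B$. For $k=0$, take a function whose support is an $\omega$-sequence cofinal in $\sup X$.

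Let $k\geq 1$. By Fact \ref{facts}(1) we may assume that $X$ has an increasing enumeration $\langle x_\eta\mid\eta<\omega_k\rangle$. Write $B=\bigoplus_{\eta<\omega_k}B_\eta$, where each $B_\eta$ is a sum of $\aleph_{k-1}$ nontrivial cyclic groups, and let $B_{<\eta}=\bigoplus_{\xi<\eta}B_\xi$. Build $c$ by setting $c_{x_\eta}=t^\eta+z^\eta$. Here $t^\eta$ is a $B_{<\eta}$-valued primitive of $c\res x_\eta$. If $\cf(\eta)=\omega_{k-1}$ then $z^\eta$ is a $B_\eta$-valued $(k-1)$-cocycle on $X\cap x_\eta$ given by the induction hypothesis, and otherwise $z^\eta=0$.

Suppose that $c=db$ over $A$. Let $A_\eta$ be generated by $B_{<\eta}$ and the values of $b\res x_\eta$. For club many $\eta$ we have $A_\eta\cap B=B_{<\eta}$; fix such an $\eta$ of cofinality $\omega_{k-1}$. Then $B_\eta$ embeds in $A/A_\eta$, and (\ref{homotopy}) gives $z^\eta=-d(b_{x_\eta})$ modulo $A_\eta$. This contradicts the choice of $z^\eta$.
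\end{proof}

Combining these lemmas with the diagonalization of \cite[Theorem 3.26]{BLH} gives the following.

\begin{lemma}\label{diamond}
If $n\geq 1$ and $\diamondsuit(S^{\omega_n}_{\omega_{n-1}})$ holds, then $\HH^n(\omega_n,A)\neq 0$ for all $A\neq 0$.
\end{lemma}
\begin{proof}
By Lemmas \ref{channels} and \ref{large}, we may assume that $|A|<\aleph_n$ and that $\HH^{n-1}(\delta,A)\neq 0$ whenever $\cf(\delta)=\omega_{n-1}$. Let the diamond sequence $\langle b^\delta\rangle$ guess the restrictions of elements of $C^{n-1}(\omega_n,A)$. Build a cocycle $c$ so that, whenever $b^\delta$ is a primitive of $c\res\delta$, the cocycle $c_\delta-b^\delta$ is not a coboundary. If $c=db$, then any $\delta$ with $b\res\delta=b^\delta$ contradicts (\ref{homotopy}).
\end{proof}

\subsection{Vanishing implies uniformization}\label{uniformization}
In this subsection, fix $n\geq 2$ and let $\mu=\omega_{n-2}$, $\kappa=\omega_{n-1}$, $\lambda=\omega_n$, and $S=S^\lambda_\kappa$. For $0<\alpha<\lambda$, fix a surjection $e_\alpha:\kappa\to\alpha$ and let $J^\alpha_i=e_\alpha[i]$.

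\begin{definition}
Let $\vec E=\langle E_\delta\mid\delta\in S\rangle$ be a sequence of clubs in $\kappa$. An \emph{$\vec E$-collision} is a triple $(\delta,\varepsilon,i)$ such that $\delta\neq\varepsilon$ are in $S$, $i\in E_\delta\cap E_\varepsilon$, $\cf(i)=\mu$, and $J^\delta_i=J^\varepsilon_i$.
\end{definition}

\begin{lemma}\label{collision}
For every $\vec E$ there is an $\vec E$-collision.
\end{lemma}
\begin{proof}
Let $\langle M_i\mid i<\kappa\rangle$ be a continuous $\in$-chain of elementary submodels of $H(\theta)$ of size $\mu$, with $\mu\subseteq M_0$ and $\vec e,\vec E\in M_0$. Let $N$ be its union. Then $\varepsilon=N\cap\lambda$ is in $S$, and $J^\varepsilon_i=M_i\cap\lambda$ for club many $i$. Fix such an $i\in E_\varepsilon$ of cofinality $\mu$. Since $i$ and $M_i\cap\lambda$ belong to $N$, some $\delta\in S\cap N$ also satisfies $i\in E_\delta$ and $J^\delta_i=M_i\cap\lambda$.
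\end{proof}

\begin{lemma}\label{unif}
Suppose that $\HH^n(\lambda,A)=0$ for some $A\neq 0$. Then for every $f:S\times\kappa\to 2$ there is an $\vec E$ such that $f(\delta,i)=f(\varepsilon,i)$ for all $\vec E$-collisions $(\delta,\varepsilon,i)$.
\end{lemma}
\begin{proof}
Let $B=\bigoplus_{i<\kappa}B_i$ with each $B_i=A^{(\mu)}$, and let $\pi_i:B\to B_i$ be the projection. By Lemma \ref{channels}, $\HH^n(\lambda,B)=0$. For any $B$-valued cochain $y$ on any $\delta\in S$, each $y(\vec\alpha)$ involves only finitely many summands, so
\begin{equation}\label{closure}
\pi_iy\res J^\delta_i=0\quad\text{for club many }i<\kappa.
\end{equation}
If $J\subseteq\lambda$ has cofinality $\mu$, then $\HH^{n-2}(J,B_i)\neq 0$ by Lemma \ref{large}. We may therefore fix a function $h_{J,i}:C^{n-2}(J,B_i)\to 2$ that is constant on each coset of the coboundaries and takes both values on each coset of the cocycles.

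We build a cocycle $c\in C^n(\lambda,B)$ such that, for each $\delta\in S$ and all $i$ of cofinality $\mu$ in some club, the set $J=J^\delta_i$ has cofinality $\mu$ and
\begin{equation}\label{coding}
h_{J,i}\big(\pi_i(c_\delta)_{\sup J}\res J\big)=f(\delta,i).
\end{equation}
At stages $\delta\notin S$, any primitive of $c\res\delta$ will do. At a stage $\delta\in S$, fix a primitive $t$ of $c\res\delta$ and an increasing continuous sequence $\langle\sigma_i\mid i<\kappa\rangle$ cofinal in $\delta$. Write $J_i=J^\delta_i$ and $Y_i=\{\sigma_l\mid l<i\}$. Let $Z$ be the set of $i$ of cofinality $\mu$ such that $Y_i$ is a cofinal subset of $J_i$. It contains all points of cofinality $\mu$ in some club, and $\sup J_i=\sigma_i$ for $i\in Z$. For each $i\in Z$, choose a cocycle $z^i\in C^{n-2}(J_i,B_i)$ with
\[h_{J_i,i}(\pi_it_{\sigma_i}\res J_i+z^i)=f(\delta,i).\]
Now build an $(n-1)$-cocycle $y$ on $Y_\kappa$ by recursion. At stage $i$, the cocycle $y\res Y_i$ takes values in $\bigoplus_{l<i}B_l$. Let $y_{\sigma_i}$ be a primitive of it with values in that subgroup, plus $z^i\res Y_i$ if $i\in Z$. Extend $y$ to a cocycle on $\delta$, and set $c_\delta=t+y$.

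To verify (\ref{coding}), take $i\in Z$ satisfying (\ref{closure}) for $y$. By (\ref{homotopy}), $\pi_iy_{\sigma_i}\res J_i$ is a cocycle. It agrees with $z^i$ on the cofinal set $Y_i$, so it differs from $z^i$ by a coboundary. This gives (\ref{coding}).

By hypothesis, $c=db$ for some $b$. Two applications of (\ref{homotopy}) show that, for $\sigma<\delta$,
\[(c_\delta)_\sigma=b_\sigma-b_\delta\res\sigma+d\big((b_\delta)_\sigma\big).\]
Let $E_\delta$ be a club witnessing both (\ref{coding}) and the instance $y=b_\delta$ of (\ref{closure}). If $i\in E_\delta$ has cofinality $\mu$ and $J=J^\delta_i$, then $f(\delta,i)=h_{J,i}(\pi_ib_{\sup J}\res J)$. The right-hand side depends only on $J$ and $i$.
\end{proof}

\begin{theorem}\label{arithmetic}
If $n\geq 2$ and $2^{\aleph_{n-2}}>\aleph_{n-1}$, then $\HH^n(\omega_n,A)\neq 0$ for all $A\neq 0$.
\end{theorem}
\begin{proof}
Suppose not. Fix distinct functions $r_\delta:\mu\to 2$ for $\delta\in S$. For each $\xi<\mu$, apply Lemma \ref{unif} to $(\delta,i)\mapsto r_\delta(\xi)$. Intersecting the resulting $\mu$ clubs at each $\delta$ gives an $\vec E$ with no collisions, contrary to Lemma \ref{collision}.
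\end{proof}

\subsection{The second cohomology group of $\omega_2$}\label{second}
When $n=2$, every nonzero limit ordinal below $\kappa$ has cofinality $\mu$. So Lemma \ref{unif} gives information on an entire club, and this is enough for a contradiction.

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that $\HH^2(\omega_2,A)=0$ with $A\neq 0$, and keep the notation above, with $n=2$. Let $\mathfrak{A}=(H(\theta),\in,\lhd,\vec e\,)$, where $\lhd$ is a well-ordering. Write $\Hull(a)$ for the countable elementary submodel consisting of the elements definable from $a$. For $\delta\in S$, let $E_\delta$ be the intersection of all clubs in $\omega_1$ that belong to $\Hull(\delta)$. It consists of nonzero limit ordinals.

If $(\delta,\varepsilon,i)$ is an $\vec E$-collision, then $(\delta,i)$ and $(\varepsilon,i)$ have the same type in $\mathfrak{A}$. Indeed, for each formula $\varphi$, the function recording the truth value of $\varphi(\delta,i)$ is definable in $\mathfrak{A}$. Hence so is the $\lhd$-least sequence $\vec E^\varphi$ that Lemma \ref{unif} provides for this function. It follows that every $\vec E$-collision is an $\vec E^\varphi$-collision.

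By Lemma \ref{collision}, there is a least $\delta$ that is the first coordinate of an $\vec E$-collision. Fix a corresponding $\varepsilon$, so that $\delta<\varepsilon$. The set of $i$ for which $(\delta,\varepsilon,i)$ is a collision is closed. It is also bounded, because $\delta\in J^\varepsilon_i$ for all large $i$. Let $i$ be its maximum, and put $M=\Hull(\delta,i)$ and $M'=\Hull(\varepsilon,i)$. There is an isomorphism $\pi:M\to M'$ with $\pi(\delta)=\varepsilon$. In particular, $M\cap\omega_1$ and $M'\cap\omega_1$ are the same ordinal $l$, and $l>i$.

Let $\alpha\leq\delta$ be the least ordinal of $M$ moved by $\pi$, and let $\beta=\pi(\alpha)$. Then $M\cap\alpha=M'\cap\beta$. If $\cf(\alpha)\leq\omega$, then $\alpha$ and $\beta$ would both be the least strict upper bound of this set. So $\alpha,\beta\in S$. Moreover,
\[J^\alpha_l=M\cap\alpha=M'\cap\beta=J^\beta_l,\]
and $l\in E_\alpha\cap E_\beta$ because $\Hull(\alpha)\subseteq M$ and $\Hull(\beta)\subseteq M'$. Thus $(\alpha,\beta,l)$ is a collision. The minimality of $\delta$ gives $\alpha=\delta$, and hence $\beta=\varepsilon$. This contradicts the maximality of $i$.
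\end{proof}

\section{Consistency Results}

\subsection{Descent}\label{descent}
A forcing whose square preserves uncountable cofinality cannot trivialize a nontrivial $1$-cocycle \cite[Lemma 3.10]{BLH}. The direct generalization to degree $2$ is false \cite{Li}. We prove a generalization to all degrees in which the hypothesis on cofinality is replaced by the vanishing of the lower cohomology groups. The strategy is that of faithfully flat descent in algebra.

Fix a group $B$ and forcings $\bb{U}_1,\dots,\bb{U}_k$. For $I\subseteq\{1,\dots,k\}$, let $B[I]$ be the group of $\prod_{i\in I}\bb{U}_i$-names for elements of $\check B$, modulo forced equality. Thus $B[\varnothing]=B$, and $B[I]\subseteq B[I']$ when $I\subseteq I'$. We write a name as a function $f(x_1,\dots,x_k)$ of mutually generic filters. An equation between such expressions means that it is forced by the product adding all the filters that appear in it. Let
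\[\Delta_if=f(\dots,x_i,\dots)-f(\dots,x_i',\dots),\]
where $x_i'$ is generic for a further copy of $\bb{U}_i$. Call $f\in B[\{1,\dots,k\}]$ \emph{degenerate} if $f=\sum_{i=1}^k f_i$ with each $f_i\in B[\{1,\dots,k\}\setminus\{i\}]$.

The next two lemmas are proved by induction on $k$, simultaneously for all generic extensions of $V$.

\begin{lemma}\label{corner}
A name $f\in B[\{1,\dots,k\}]$ is degenerate if and only if $\Delta_1\cdots\Delta_kf=0$.
\end{lemma}
\begin{proof}
The forward direction is clear, as is the case $k=0$. Suppose that $k\geq 1$ and $\Delta_1\cdots\Delta_kf=0$. Below a condition $(p_1,\dots,p_k)$ that decides it, $f$ is constant and hence degenerate. It therefore suffices to show that degeneracy below a condition persists when any one coordinate of the condition is replaced by the trivial condition. By symmetry we consider the first coordinate. We may replace $\bb{U}_i$ by $\bb{U}_i\res p_i$ for $i\geq 2$.

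So suppose that $f=\sum_if_i$ whenever $p_1\in x_1$, where $f_i$ does not involve $x_i$. The name $f_1$ makes sense without any restriction on $x_1$. Let
\[g=\Delta_2\cdots\Delta_k(f-f_1),\]
and write $g=g(x_1,y)$, where $y$ lists the remaining filters. Since $\Delta_1g=0$, we have $g(x_1,y)=g(x_1',y)$. Also $g(x_1',y)=0$ when $p_1\in x_1'$. Hence $g=0$. By the induction hypothesis in $V[x_1]$, the name $(f-f_1)(x_1,\cdot)$ is degenerate in the variables $x_2,\dots,x_k$. Choosing $\bb{U}_1$-names for its summands shows that $f$ is degenerate.
\end{proof}

For $0\leq q\leq k$ let $K^q(B)=\prod_{|I|=q}B[I]$. Define $\partial:K^q(B)\to K^{q+1}(B)$ by $(\partial f)_I=\sum_{l=0}^q(-1)^lf_{I^l}$.

\begin{lemma}\label{exact}
For $k\geq 1$, the sequence $0\to K^0(B)\to K^1(B)\to\dots\to K^k(B)$ is exact.
\end{lemma}
\begin{proof}
Clearly $\partial\partial=0$, and $\partial$ is injective on $K^0(B)$. Suppose that $1\leq q<k$, $f\in K^q(B)$, and $\partial f=0$. Let $f'$ consist of the components $f_I$ with $k\notin I$.

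We claim that $f'$ is a coboundary in the complex for $\bb{U}_1,\dots,\bb{U}_{k-1}$. If $q<k-1$, this is the induction hypothesis. If $q=k-1$, then $f'$ is a single name. The equation $\partial f=0$ expresses it as a sum of names, each omitting one of $x_1,\dots,x_{k-1}$. So $\Delta_1\cdots\Delta_{k-1}f'=0$, and Lemma \ref{corner} proves the claim.

After subtracting a coboundary, we may thus assume that $f'=0$. In $V[x_k]$, the components $f_{I\cup\{k\}}$ then form a cocycle of degree $q-1<k-1$ in the complex for $\bb{U}_1,\dots,\bb{U}_{k-1}$. By the induction hypothesis, this cocycle is zero if $q=1$, and is a coboundary $\partial e'$ if $q>1$. In the first case $f=0$. In the second, let $e_{I\cup\{k\}}$ be a name for $e'_I$ and let $e_I=0$, for $k\notin I$. Then $\partial e=f$.
\end{proof}

\begin{theorem}\label{descentthm}
Let $n\geq 1$, let $c\in C^n(\delta,A)$ be a cocycle, and let $\bb{P}$ be a forcing such that
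\begin{enumerate}
\item $\bb{P}$ forces that $c$ is a coboundary;
\item for $2\leq q\leq n+1$, the power $\bb{P}^q$ forces that $\HH^m(\delta,A)=0$ for all $0\leq m<n$.
\end{enumerate}
Then $c$ is a coboundary.
\end{theorem}
\begin{proof}
Take $k=n+2$ and $\bb{U}_i=\bb{P}$ for all $i$. Let $K^{q,m}$ be the product, over $|I|=q$, of the groups of $\bb{P}^I$-names for $m$-cochains on $\delta$. The maps $\partial:K^{q,m}\to K^{q+1,m}$ and $d:K^{q,m}\to K^{q,m+1}$ commute. A name for a cochain amounts to a family of names for elements of the ground model groups $\bigoplus_\alpha A$. So $K^{\bullet,m}$ is a product of complexes of the form $K^\bullet(B)$, and by Lemma \ref{exact} it is exact at every $q\leq n+1$.

Let $b^0=c$, and choose $b^q\in K^{q,n-q}$ with $db^q=\partial b^{q-1}$ for $1\leq q\leq n+1$. For $q=1$ this is possible by (1). For $q\geq 2$ it is possible by (2), because $d\partial b^{q-1}=\partial\partial b^{q-2}=0$. Likewise $d\partial b^{n+1}=0$. As $d$ is injective on $(-1)$-cochains, $\partial b^{n+1}=0$.

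Now work downward. If $1\leq q\leq n+1$ and $\partial b^q=0$, write $b^q=\partial e$ with $e\in K^{q-1,n-q}$. Then $\partial(b^{q-1}-de)=0$. If $q>1$, replace $b^{q-1}$ by $b^{q-1}-de$, which does not change $db^{q-1}$, and continue. If $q=1$, then $e$ is a cochain in $V$ and $c=de$.
\end{proof}

\subsection{Trivial cohomology off the diagonal}\label{off}
The next lemma combines the absorption argument of \cite{Magidor} with the trivialization used in \cite[Theorem 3.12]{BLH}. We use the following standard fact \cite[\S 14]{Cummings}: if $\mu$ is regular, $\chi^{<\mu}=\chi\geq\mu$, and $\bb{R}$ is $\mu$-closed of size at most $\chi$, then $\bb{R}\times\Coll(\mu,\chi)$ is forcing equivalent to $\Coll(\mu,\chi)$.

\begin{lemma}\label{embedding}
Let $\mu$ be regular and uncountable, and let $\kappa>\mu$ be supercompact. Let $G$ be $\Coll(\mu,{<}\kappa)$-generic, and let $H$ be generic over $V[G]$ for a $\kappa$-directed closed forcing $\bb{R}$. In $V[G][H]$, suppose that $\cf(\delta)\geq\kappa$ and that $c\in C^n(\delta,A)$ is a cocycle. Then some $\mu$-directed closed $\bb{P}\in V[G][H]$ forces that $c$ has a primitive with values in a group containing $A$.
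\end{lemma}
\begin{proof}
Assume that the underlying set of $\bb{R}$ is an ordinal. Fix a strong limit cardinal $\chi$ of cofinality at least $\kappa$ above that ordinal and $\delta$. Let $j:V\to M$ be a $\chi$-supercompactness embedding with critical point $\kappa$, and write $j(\Coll(\mu,{<}\kappa))=\Coll(\mu,{<}\kappa)\times\bb{C}$. The forcing $\bb{C}$ is $\mu$-directed closed in $V[G][H]$, and it has $\Coll(\mu,\chi)$ as a factor. So $\bb{R}\times\bb{C}$ is equivalent to $\bb{C}$ in $M[G]$.

Let $K$ be $\bb{C}$-generic over $V[G][H]$. Then $M'=M[G][H][K]$ is a $\bb{C}$-generic extension of $M[G]$, and $j$ lifts to $j:V[G]\to M'$. In $M'$, the set $j[H]$ is directed and of size less than $j(\kappa)$, so it has a lower bound $r\in j(\bb{R})$. Since $M'$ is closed under ${<}\mu$-sequences in $V[G][H][K]$, the forcing $j(\bb{R})$ is $\mu$-directed closed there. Let $\bb{P}=\bb{C}*(j(\bb{R})\res r)$.

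In the extension by $\bb{P}$, the embedding $j$ lifts to $V[G][H]$. In the target model, $j(\delta)$ has cofinality at least $j(\kappa)>\chi$, so $\eta=\sup j[\delta]<j(\delta)$. Define
\[b(\vec\alpha)(\xi)=j(c)_\eta(j(\vec\alpha))(j(\xi)).\]
Then $b\in C^{n-1}(\delta,j(A))$. By (\ref{homotopy}), $db=c$ once we identify $A$ with $j[A]\subseteq j(A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\kappa_0=\omega_1$, and let $\kappa_1<\kappa_2<\cdots$ be supercompact. Let $W$ be the extension of $V$ by the full-support iteration whose $n^{\mathrm{th}}$ step, for $n\geq 1$, is $\Coll(\kappa_{n-1},{<}\kappa_n)$. The first $n-1$ steps preserve the supercompactness of $\kappa_n$, and the part after the $n^{\mathrm{th}}$ step is $\kappa_n$-directed closed. In $W$ we have $\kappa_n=\omega_{n+1}$. We prove the following by induction on $n\geq 0$.
\begin{itemize}
\item[$(*)_n$] In every extension of $W$ by an $\omega_{n+1}$-directed closed forcing, $\HH^n(\delta,A)=0$ for all groups $A$ and all $\delta$ with $\cf(\delta)\geq\omega_{n+1}$.
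\end{itemize}
The statement $(*)_0$ is Fact \ref{facts}(3). Let $n\geq 1$. Work in an extension $W'$ as in $(*)_n$, and let $c\in C^n(\delta,A)$ be a cocycle with $\cf(\delta)\geq\omega_{n+1}$. Apply Lemma \ref{embedding} over the model given by the first $n-1$ steps, with $\mu=\kappa_{n-1}$ and $\kappa=\kappa_n$. We obtain an $\omega_n$-directed closed $\bb{P}\in W'$ forcing that $c$ is a coboundary over some $B\supseteq A$.

For each $q\geq 1$, the extension of $W'$ by $\bb{P}^q$ is an $\omega_n$-directed closed extension of $W$ in which $\cf(\delta)\geq\omega_n$. By $(*)_0,\dots,(*)_{n-1}$, the cohomology of $\delta$ vanishes there in all degrees below $n$, for all coefficient groups. This gives hypothesis (2) of Theorem \ref{descentthm}. It also gives hypothesis (1), because in the extension by $\bb{P}$ the sequence
\[0=\HH^{n-1}(\delta,B/A)\longrightarrow\HH^n(\delta,A)\longrightarrow\HH^n(\delta,B)\]
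is exact. (A similar change of coefficients appears in \cite{Li}.) Hence $c$ is a coboundary in $W'$, which proves $(*)_n$.

By Fact \ref{facts}(2), it follows that in $W$ we have $\HH^n(\delta,A)=0$ whenever $n\geq 1$ and $\cf(\delta)\neq\omega_n$. Finally, the $n^{\mathrm{th}}$ step of the iteration adds a Cohen subset of $\kappa_{n-1}=\omega_n$, and hence a $\diamondsuit(S^{\omega_n}_{\omega_{n-1}})$-sequence. The remaining forcing is $\omega_n$-closed and so preserves this sequence. Lemma \ref{diamond} and Fact \ref{facts}(4) complete the proof.
\end{proof}

\subsection{Forcing a primitive}\label{forcing}
Fix $n\geq 3$, and let $\kappa=\omega_{n-1}$ and $\lambda=\omega_n$. Assume that $\kappa^{<\kappa}=\kappa$, that $|A|\leq\kappa$, and that $c\in C^n(\lambda,A)$ is a cocycle.

\begin{definition}
The conditions of $\bb{T}(c)$ are the primitives $s$ of $c\res\gamma$, where $\gamma<\lambda$ and $\cf(\gamma)<\kappa$. We call $\gamma$ the \emph{height} of $s$, and regard it as part of the condition. The order is end-extension.
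\end{definition}

The union of a decreasing sequence of fewer than $\kappa$ conditions is a condition. A union of $\kappa$ conditions need not extend to one, and the following device controls when it does. Fix $\delta<\lambda$ and let $t=c_{\delta+1}$, which is a primitive of $c\res(\delta+1)$. If $s$ is a primitive of $c\res\gamma$ and $\gamma\leq\delta$, then a \emph{$\delta$-witness} for $s$ is a $u\in C^{n-2}(\gamma,A)$ such that $s=t\res\gamma+du$.

\begin{lemma}\label{witness}\hfill
\begin{enumerate}
\item Every condition of height at most $\delta$ has a $\delta$-witness. Every primitive that has a $\delta$-witness extends to a condition of height $\delta+1$.
\item If $s\subseteq s'$ are conditions of height at most $\delta$ and the height of $s$ has cofinality $\omega$, then every $\delta$-witness for $s$ extends to one for $s'$.
\item Each condition $s$, of height $\gamma$, has a set $\Succ(s)$ of at most $\kappa$ extensions of height $\gamma+1$ such that, for all $\delta>\gamma$, every $\delta$-witness for $s$ extends to a $\delta$-witness for some member of $\Succ(s)$.
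\end{enumerate}
\end{lemma}
\begin{proof}
(1) The first assertion holds because $\HH^{n-1}(\gamma,A)=0$ when $\cf(\gamma)<\kappa$. For the second, extend the witness by zero to $\bar u$ on $\delta+1$, and take $t+d\bar u$.

(2) Let $s$ have height $\gamma$, and let $u$ and $u'$ be witnesses for $s$ and $s'$. Then $u-u'\res\gamma$ is a cocycle of degree $n-2\geq 1$. Since $\cf(\gamma)=\omega$, it equals $dv$ for some $v$. Extend $v$ by zero to $\bar v$. Then $u'+d\bar v$ is as required. This is the step that fails for $n=2$.

(3) If $s'$ and $s''$ extend $s$ to height $\gamma+1$, then $s'_\gamma-s''_\gamma$ is an $(n-2)$-cocycle on $\gamma$, by (\ref{homotopy}). Call $s'$ and $s''$ equivalent if this cocycle is a coboundary $dv$. In that case $s''=s'+d\hat v$, where $\hat v\in C^{n-2}(\gamma+1,A)$ is defined by $\hat v\res\gamma=0$ and $\hat v_\gamma=v$. Computing cohomology on a cofinal subset of $\gamma$ of size less than $\kappa$ shows that there are at most $\kappa^{<\kappa}=\kappa$ equivalence classes. Let $\Succ(s)$ be a set of representatives.

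Given a $\delta$-witness $u$ for $s$, extend it by zero to $\bar u$ on $\gamma+1$. Put $s'=t\res(\gamma+1)+d\bar u$, and let $s''\in\Succ(s)$ be equivalent to $s'$. Then $\bar u+\hat v$ extends $u$ and is a $\delta$-witness for $s''$.
\end{proof}

By item (1), the conditions of height above any given $\delta$ are dense. So $\bb{T}(c)$ adds a primitive of $c$.

\subsection{Trivial cohomology on the diagonal}\label{on}
Assume $\GCH$, and keep $n$, $\kappa$, and $\lambda$ as above. Let $\langle\bb{P}_\alpha,\dot{\bb{Q}}_\zeta\mid\alpha\leq\lambda^+,\ \zeta<\lambda^+\rangle$ be an iteration with supports of size at most $\kappa$, in which $\dot{\bb{Q}}_\zeta$ names $\bb{T}(\dot c^\zeta)$. Here $\dot c^\zeta$ names an $n$-cocycle on $\lambda$ whose coefficient group has an ordinal $\leq\kappa$ as its underlying set. Each $\bb{P}_\alpha$ is $\kappa$-closed. Call a condition $q$ \emph{flat} if $q\res\zeta$ decides $q(\zeta)$ for every $\zeta$.

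\begin{lemma}\label{iteration}
For every $\alpha\leq\lambda^+$, the forcing $\bb{P}_\alpha$ adds no $\kappa$-sequences of ordinals, and its flat conditions are dense.
\end{lemma}
\begin{proof}
We argue by induction on $\alpha$. For $\zeta<\alpha$, the induction hypothesis implies that the conditions of $\dot{\bb{Q}}_\zeta$ are forced to lie in $V$ and that Lemma \ref{witness} applies to $\dot{\bb{Q}}_\zeta$. Fix names for the functions $\Succ$. Call $N\prec H(\theta)$ \emph{suitable} if it has size $\kappa$, is closed under ${<}\kappa$-sequences, and contains $\alpha$, the iteration, and this sequence of names. A generic filter is \emph{$N$-generic} if it meets each dense open set of $N$ inside $N$, and a condition is $N$-generic if it forces this.

\smallskip
\noindent\textbf{Claim.} \emph{Let $N$ be suitable, $\delta=N\cap\lambda$, and $p\in N\cap\bb{P}_\alpha$. There is an $N$-generic $q\leq p$ such that, for each $\zeta\in N\cap\alpha$, $q\res\zeta$ forces $q(\zeta)$ to have height above $\delta$.}

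\smallskip
\noindent\emph{Proof of the claim.} Let $\langle D_l\mid l<\kappa\rangle$ list the dense open subsets of $\bb{P}_\alpha$ in $N$. Write $N\cap\alpha$ as an increasing continuous union of sets $w_i$ $(i<\kappa)$ of size less than $\kappa$. Let $T=S^\kappa_\omega$. Since $\kappa\geq\omega_2$, $\GCH$ implies $\diamondsuit(T)$ \cite{Gregory}. So there are functions $g_i:w_i\times i\to N$ $(i\in T)$ such that every $g:(N\cap\alpha)\times\kappa\to N$ extends $g_i$ for unboundedly many $i\in T$. This remains true after $\kappa$-closed forcing. Note that each $g_i$ belongs to $N$.

We first choose conditions $r_i\in N\cap\bb{P}_\alpha$ for $i\in T$, by recursion. These determine, in each $V[G_\zeta]$, a decreasing \emph{passive sequence} $\langle s_i\mid i<\kappa\rangle$ in $\bb{Q}_\zeta$, by the following rules:
\begin{enumerate}
\item[(a)] $s_0=p(\zeta)$, and unions are taken at limits;
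\item[(b)] for $i\in T$, $s_{i+1}=r_i(\zeta)$ if this extends $s_i$, and $s_{i+1}=s_i$ otherwise;
\item[(c)] for $i\notin T$, $s_{i+1}=s_i$.
\end{enumerate}
The $i^{\mathrm{th}}$ term depends only on $p$ and $\langle r_l\mid l\in T\cap i\rangle$, both of which lie in $N$. At stage $i\in T$, define $p_i\in N\cap\bb{P}_\alpha$ as follows. For $\zeta\notin w_i$, let $p_i(\zeta)$ name the $i^{\mathrm{th}}$ term of the passive sequence at $\zeta$. For $\zeta\in w_i$, let $p_i(\zeta)$ name $\bigcup_{l<i}g_i(\zeta,l)$ if this is a condition, and the trivial condition otherwise. Choose $r_i\leq p_i$ in $N\cap\bigcap_{l<i}D_l$.

Next we define $q$, with support $N\cap\alpha$. Fix $\zeta\in N\cap\alpha$ and work in $V[G_\zeta]$. If $G_\zeta$ is not $N$-generic, let $q(\zeta)=p(\zeta)$. Otherwise $N[G_\zeta]\cap V=N$, and we build a decreasing sequence $\langle s^\zeta_i\mid i<\kappa\rangle$ in $\bb{Q}_\zeta$. It follows rules (a)--(c), except that when $i\notin T$ and $\zeta\in w_i$ we choose $s^\zeta_{i+1}\in\Succ(s^\zeta_i)$, in a way specified below. By induction, each $s^\zeta_i$ lies in $N$ and so has height less than $\delta$. At successor steps this is because $r_i(\zeta)$ and all members of $\Succ(s^\zeta_i)$ lie in $N[G_\zeta]\cap V$. At limit steps it follows from the closure of $N$.

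Let $i_0$ be the least $i\notin T$ with $\zeta\in w_i$. For $i\geq i_0$ we maintain an increasing sequence of $\delta$-witnesses $u_i$ for $s^\zeta_i$. We start with Lemma \ref{witness}(1) and take unions at limits. For $i\notin T$, we use Lemma \ref{witness}(3) to choose $s^\zeta_{i+1}$ and $u_{i+1}$ together. For $i\in T$ above $i_0$, the heights increase cofinally often below $i$, so the height of $s^\zeta_i$ has cofinality $\omega$. Lemma \ref{witness}(2) then supplies $u_{i+1}$. In the end, $\bigcup_iu_i$ is a $\delta$-witness for $\bigcup_is^\zeta_i$. Let $q(\zeta)$ be a condition of height $\delta+1$ extending $\bigcup_is^\zeta_i$.

It remains to show, by induction on $\beta\in N\cap(\alpha+1)$, that $q\res\beta$ is $N$-generic for $\bb{P}_\beta$. Let $q\res\beta\in G_\beta$. By the induction hypothesis, $s^\zeta_l$ is defined for all $\zeta\in N\cap\beta$. Put $g(\zeta,l)=s^\zeta_l$ for these $\zeta$, and $g(\zeta,l)=\varnothing$ for the others. Consider any $i\in T$ with $g_i\subseteq g$. Then $p_i(\zeta)$ evaluates to $s^\zeta_i$ for every $\zeta\in N\cap\beta$. For $\zeta\in w_i$ this holds because the guess is correct. For $\zeta\notin w_i$ it holds because the sequence at $\zeta$ has so far been passive.

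We now check by induction on $\zeta\leq\beta$ that $r_i\res\zeta\in G_\zeta$. Limit steps are automatic in an iteration, and the support of $r_i$ is contained in $N$. If $\zeta\in N\cap\beta$ and $r_i\res\zeta\in G_\zeta$, then $r_i(\zeta)$ extends $p_i(\zeta)=s^\zeta_i$. By rule (b), $r_i(\zeta)=s^\zeta_{i+1}\subseteq q(\zeta)$, and so $r_i\res(\zeta+1)\in G_{\zeta+1}$.

Thus $r_i\res\beta\in G_\beta$ for unboundedly many $i\in T$. If $D\in N$ is dense open in $\bb{P}_\beta$, then $\{r\mid r\res\beta\in D\}$ is some $D_l$, so $r_i\res\beta\in D\cap N$ for all $i>l$. This proves the claim.

\smallskip
Now let $p\in\bb{P}_\alpha$, and let $\dot f$ name a $\kappa$-sequence of ordinals. Choose suitable models $N_m$ and conditions $p\geq q_0\geq q_1\geq\cdots$ so that $p,\dot f\in N_0$, each $q_m$ is as in the claim for $N_m$, and $N_m,q_m\in N_{m+1}$. Let $N=\bigcup_mN_m$, and let $q$ be the coordinatewise union of the $q_m$. Then $q$ has support contained in $N$, and $q\res\beta$ is $N$-generic for every $\beta\in N\cap(\alpha+1)$.

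We show by induction on such $\beta$ that, for each $r\in N\cap\bb{P}_\beta$, the condition $q\res\beta$ either extends $r$ or is incompatible with it. Together with $N$-genericity, this implies that $q\res\beta$ decides every $\bb{P}_\beta$-name in $N$ for an element of $V$, with a value in $N$.

Suppose that this holds for all $\zeta\in N\cap\beta$, and fix $r\in N\cap\bb{P}_\beta$. For each such $\zeta$, the condition $q\res\zeta$ decides every $q_m(\zeta)$. It therefore decides $q(\zeta)$, with a value of height at least $N\cap\lambda$. It also decides $r(\zeta)$, with a value of smaller height. If the second value is an initial segment of the first for every $\zeta\in N\cap\beta$, then $q\res\beta\leq r$. Otherwise the two values are incomparable for some $\zeta$, and $q\res\beta$ is incompatible with $r$.

It follows that $q$ is flat and decides $\dot f(\xi)$ for all $\xi<\kappa$.
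\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
First fix $n\geq 3$. A flat condition is determined up to equivalence by its sequence of values, and each coordinate has at most $\lambda^\kappa=\lambda$ possible values. So $\bb{P}_\alpha$ has a dense subset of size at most $\lambda$ for $\alpha<\lambda^+$, and $\bb{P}_{\lambda^+}$ has one of size $\lambda^+$. Flat conditions whose values agree on their common support are compatible. By the $\Delta$-system lemma, $\bb{P}_{\lambda^+}$ is $\lambda^+$-cc. With Lemma \ref{iteration}, this shows that it preserves cofinalities and $\GCH$.

Each group on an ordinal $\leq\kappa$, and each cocycle on $\lambda$ with values in it, appears at a stage before $\lambda^+$. By the usual bookkeeping, we can arrange that every such $n$-cocycle is named by some $\dot c^\zeta$. Call the resulting forcing $\bb{B}_n$. It is $\omega_{n-1}$-closed, adds no $\omega_{n-1}$-sequences of ordinals, and forces that $\HH^n(\omega_n,A)=0$ whenever $|A|<\aleph_n$.

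Now force with the full-support iteration $\bb{B}_3*\dot{\bb{B}}_4*\cdots$. The part after $\dot{\bb{B}}_n$ adds no $\omega_n$-sequences of ordinals, since $\dot{\bb{B}}_{n+1}$ adds none and the remainder is $\omega_{n+1}$-closed. So it preserves the vanishing obtained at $\omega_n$. It follows also that cofinalities and $\GCH$ are preserved below $\aleph_\omega$. The cardinal $\aleph_{\omega+1}$ is preserved, for otherwise it would acquire cofinality some $\omega_n$, and would do so already at a finite stage. No $\omega$-sequences are added, so $2^{\aleph_\omega}=\aleph_\omega^{\aleph_0}=\aleph_{\omega+1}$. The iteration has a dense subset of size $\aleph_{\omega+1}$, which takes care of larger cardinals. Finally, $\HH^n(\omega_n,A)\neq 0$ when $|A|\geq\aleph_n$, by Lemma \ref{large}.
\end{proof}

\section{Conclusion and questions}

The table below records the status of $\chm^n(\lambda,\bb{Z}_d)$. Boldface entries are theorems of $\ZFC$. Each remaining entry is nonzero in $\mathrm{L}$, by \cite{BLH}. It is zero in the model of Theorem \ref{C} if it lies on the diagonal, and zero in the model of Theorem \ref{A} otherwise.

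\begin{center}
\medskip
\small
\begin{tabular}{l|ccccc}
$\chm^4$ & \textbf{0} & \textbf{0} & \textbf{0} & \emph{independent} & \emph{independent}\\
$\chm^3$ & \textbf{0} & \textbf{0} & \emph{independent} & \emph{independent} & \emph{independent}\\
$\chm^2$ & \textbf{0} & \textbf{nonzero} & \emph{independent} & \emph{independent} & \emph{independent}\\
$\chm^1$ & \textbf{nonzero} & \emph{independent} & \emph{independent} & \emph{independent} & \emph{independent}\\
\hline
& $\omega_1$ & $\omega_2$ & $\omega_3$ & $\omega_4$ & $\aleph_{\omega+1}$
\end{tabular}
\medskip
\end{center}

Thus, granted the consistency of infinitely many supercompact cardinals, the only pairs $(n,\lambda)$ with $n\geq 1$ and $\lambda$ regular at which integral cohomology is provably nonzero are $(1,\omega_1)$ and $(2,\omega_2)$. Our two vanishing results hold in different models, and we have not been able to combine them.

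\begin{question}
Is it consistent that $\chm^n(\lambda,\bb{Z}_d)=0$ for all $n\geq 3$ and all regular $\lambda$?
\end{question}

Theorem \ref{A} needs large cardinals, since its conclusion implies the failure of $\square(\lambda)$ at every regular $\lambda>\omega_1$ \cite[Theorem 3.21]{BLH}. We do not know whether it needs as many as we have used.

\begin{question}
Can the conclusion of Theorem \ref{A} be forced from finitely many supercompact cardinals?
\end{question}

\end{document}
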